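\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\M{\mathcal{M}}
\def\E{\mathbb{E}}
\def\one{\mathbf{1}}
\def\tilde{\widetilde}
\def\epsilon{\varepsilon}
\def\supp{\mathrm{supp}\,}
\def\dist{\mathrm{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{pro}[theo]{\bf Proposition}
\newtheorem{cor}[theo]{\bf Corollary}
\newtheorem{defi}[theo]{\bf Definition}

\begin{document}
\title{\bf Classification of transition fronts for bistable and ignition equations in $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify all generalized transition fronts of $u_t=\Delta u+f(u)$ in $\R^N$, when $f$ is Lipschitz continuous, is nonincreasing near its zeros $0$ and $1$, and has nonzero integral. Nothing is assumed about the shape or the speed of the fronts. If there is no planar front, there is no transition front. Otherwise, transition fronts are in one-to-one correspondence with the nonzero finite measures on the unit sphere whose support lies in an open hemisphere. Arbitrary measures parametrize the entire solutions with bounded width. The measure locates the level sets up to a bounded error and is recovered from the solution by an explicit formula. In particular, we obtain the classification of traveling fronts in every dimension.
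\end{abstract}

\tableofcontents

\section{Introduction and main results}

This section recalls the notion of a transition front and what is known about these solutions in a homogeneous medium. It then states their classification, and it ends with some consequences and with the ideas of the proof.

\subsection{Transition fronts and solutions with bounded width}

We study the equation
\be\label{eq}
u_t=\Delta u+f(u),\qquad t\in\R,\ x\in\R^N,
\ee
with $N\ge2$. An {\it entire solution} is a classical solution of (\ref{eq}) with values in $[0,1]$. Throughout the paper, $f:[0,1]\to\R$ is Lipschitz continuous and, for some $\delta_*\in(0,1/4)$,
\be\label{f}
f(0)=f(1)=0,\quad f\hbox{ is nonincreasing in }[0,\delta_*]\hbox{ and in }[1-\delta_*,1],\quad\int_0^1f>0.
\ee
A negative integral is reduced to a positive one by changing $u$ into $1-u$. A {\it planar front} is a solution $\phi(x\cdot e-ct)$, where $e\in\S^{N-1}$ and
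\be\label{phi}
\phi''+c\,\phi'+f(\phi)=0,\quad\phi'<0,\quad\phi(-\infty)=1,\quad\phi(0)=\frac12,\quad\phi(+\infty)=0.
\ee
There is at most one such pair $(c,\phi)$, and $c>0$. It exists for bistable and for ignition nonlinearities, but may fail to exist for multistable ones \cite{aw,fm}.

The following notion is due to Berestycki and Hamel \cite{bh}. For each $t\in\R$, let $\R^N$ be the disjoint union of two nonempty open sets $\Omega^\pm_t$ and of their common boundary $\Gamma_t$. Assume that $\Gamma_t$ is covered by a bounded number of rotated continuous graphs, and that
\be\label{sep}
\inf_{t\in\R,\ x\in\Gamma_t}\ \sup\big\{\dist(y,\Gamma_t);\ y\in\overline{\Omega^\pm_t},\ |y-x|=r\big\}\to+\infty\ \hbox{ as }r\to+\infty.
\ee

\begin{defi}
An entire solution $u$ is a {\rm transition front} if there are such sets for which $u(t,x)\to1$ in $\Omega^+_t$ and $u(t,x)\to0$ in $\Omega^-_t$ as $\dist(x,\Gamma_t)\to+\infty$, uniformly in $t$.
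\end{defi}

We also use a weaker property, taken from Zlato\v s \cite{z}.

\begin{defi}
A function $u:\R\times\R^N\to(0,1)$ has {\rm bounded width} if, for every $\epsilon>0$, there is $L$ such that, whenever $u(t,x)\ge\epsilon$, there is $y$ with $|y-x|\le L$ and $u(t,y)\ge1-\epsilon$.
\end{defi}

By (\ref{sep}), if $u$ is a transition front, then $u$ and $1-u$ have bounded width.

\subsection{Known results}

The classification results of \cite{bh} concern {\it almost planar} fronts, for which $\Gamma_t$ is a hyperplane. For equation (\ref{eq}), Theorem~1.13 of \cite{bh} says that an almost planar invasion front, whose interfaces move at a constant speed up to a bounded error, is planar. We shall use it in the following form.

\medskip\noindent{\bf Theorem A} \cite[Theorem 1.13]{bh}. {\it Let $(c,\phi)$ solve $(\ref{phi})$. If an entire solution $u$ tends uniformly to $0$ and to $1$ as $x\cdot e-ct\to+\infty$ and $-\infty$ respectively, then $u(t,x)=\phi(x\cdot e-ct+\beta)$ for some $\beta\in\R$.}\medskip

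When $f'(0)<0$, $f'(1)<0$ and a planar front exists, Hamel \cite{h} removed the assumptions on the motion of the hyperplanes, and he proved that all transition fronts have global mean speed $c$. Guo and Hamel \cite{gh} proved that they are increasing in time. Many of them are not planar: there are conical and pyramidal traveling fronts \cite{hmr1,nt,t1}, traveling fronts attached to convex bodies \cite{t2}, and fronts which change shape \cite{gw,h,sz}. Bistable traveling fronts were classified in dimension $2$ in \cite{hmr2}. The closest classification result in higher dimensions is due to Guo and Wang \cite{gw}: a bistable transition front whose interfaces are polytopes with finitely many given normals, for very negative times, is a mixture of finitely many planar fronts. They leave the general case open.

For bistable and ignition equations, Wang \cite{w} showed that the blow-down limits of the level sets solve an eikonal equation. He asked whether traveling fronts correspond to measures on a sphere, and whether every homogeneous solution of the eikonal equation is such a limit \cite[Problems 3 and 4]{w}. The first question is the counterpart of a conjecture of Hamel and Nadirashvili \cite{hn} on the concave Fisher-KPP equation, which was recently settled by Guo, Wang and Zhou \cite{gwz}. Their proof relies on the concavity of $f$ and on the linearization at the unstable state $0$, and neither is available under (\ref{f}).

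\subsection{The classification}

Let $\M$ be the set of nonzero finite nonnegative Borel measures on $\S^{N-1}$, with the weak topology. For $\mu\in\M$, set
\be\label{psi}
\psi_\mu(x)=-\frac2c\,\ln\int_{\S^{N-1}}e^{-c\,x\cdot e/2}\,d\mu(e),\qquad\sigma_\mu=1-|\nabla\psi_\mu|^2.
\ee
The function $\psi_\mu$ is concave and $1$-Lipschitz. It is almost affine near the points where $\sigma_\mu$ is small.

\begin{defi}\label{defass}
An entire solution $u$ is {\rm associated with} $\mu\in\M$ if, for every $\epsilon>0$, there is $M_\epsilon>0$ such that
\be\label{ass}
\big|u(t,x)-\phi(\psi_\mu(x)-ct)\big|\le\epsilon\ \hbox{ whenever }\ |\psi_\mu(x)-ct|>M_\epsilon\ \hbox{ or }\ \sigma_\mu(x)<1/M_\epsilon.
\ee
\end{defi}

\begin{theo}\label{th1}
Assume $(\ref{f})$, and let $(c,\phi)$ solve $(\ref{phi})$.\par
{\rm(i)} For every $\mu\in\M$, there is a unique entire solution $u_\mu$ associated with $\mu$. The constants $M_\epsilon$ can be chosen independently of $\mu$.\par
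{\rm(ii)} The map $\mu\mapsto u_\mu$ is a homeomorphism from $\M$ onto the set of all entire solutions $0<u<1$ with bounded width, endowed with locally uniform convergence. If $u=u_\mu$ and $g\in C(\S^{N-1})$, then
\be\label{inv}
\int g\,d\mu=\lim_{t\to-\infty}\frac c2\int_{\{y;\ u(t,y)>1/2\}}\Big(\frac{c}{4\pi|y|}\Big)^{\frac{N-1}2}e^{-c(|y|+ct)/2}\,g\Big(\!-\frac y{|y|}\Big)\,dy.
\ee\par
{\rm(iii)} One has $u_\mu\le u_{\tilde\mu}$ if and only if $\mu\le\tilde\mu$. For $(s,\xi)\in\R\times\R^N$, the translate $u_\mu(\cdot+s,\cdot+\xi)$ is associated with $e^{c(cs-\xi\cdot e)/2}\,d\mu(e)$.
\end{theo}

Thus, after multiplying the integral in (\ref{psi}) by $e^{c^2t/2}$, the interface is located where the result is close to $1$. This integral solves the linear equation $\Delta V=(c^2/4)V$, in which $f$ enters only through $c$. Our main result on transition fronts needs no hypothesis beyond (\ref{f}).

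\begin{theo}\label{th2}
Assume $(\ref{f})$. If $(\ref{phi})$ has no solution, then $(\ref{eq})$ has no transition front. Otherwise, the transition fronts of $(\ref{eq})$ are exactly the solutions $u_\mu$ for which $\supp\mu$ is contained in an open hemisphere. For these fronts, one can take $\Omega^\pm_t=\{\pm(\psi_\mu-ct)<0\}$, so that $\Omega^-_t$ is convex and $\Gamma_t$ is a Lipschitz graph.
\end{theo}

For unbalanced nonlinearities in a homogeneous medium, Theorem~\ref{th2} removes from Theorem~1.13 of \cite{bh} the three assumptions that the front is almost planar, that it is an invasion, and that it has a speed. The planar fronts correspond to multiples of Dirac masses. A similar condition on supports appears for Fisher-KPP equations in \cite{ahltz}.

\subsection{Consequences and method}

\begin{cor}\label{cor}
Assume $(\ref{f})$ and $(\ref{phi})$. Let $u=u_\mu$ be any entire solution with bounded width.\par
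{\rm(i)} The function $u$ is increasing in $t$. Each level set $\{u=\lambda\}$, $0<\lambda<1$, is a graph $\{t=h_\lambda(x)\}$, and $c\,h_\lambda-\psi_\mu$ is bounded in $\R^N$.\par
{\rm(ii)} It is a traveling front $U(x-tv)$ with velocity $v\in\R^N$ if and only if $\supp\mu\subset\{e;\ e\cdot v=c\}$. Hence, for $|v|>c$, the traveling fronts with velocity $v$ and bounded width are parametrized by the nonzero finite measures on a sphere of dimension $N-2$.\par
{\rm(iii)} If, at a single time $t$, the supremum of $u(t,\cdot)$ on some half-space is less than $1$, then $u$ is a planar front.
\end{cor}

Part (ii) provides the correspondence between traveling fronts and measures sought in \cite[Problem~3]{w}. It does so directly, without the intermediate curvature equation proposed there. By (i), $c\,h_\lambda(sx)/s\to\min\{x\cdot e;\ e\in\supp\mu\}$ as $s\to+\infty$. Since every nonempty closed subset of the sphere is a support, this answers \cite[Problem~4]{w}. We do not treat heterogeneous media, nor the balanced case $\int_0^1f=0$, whose fronts are of a different nature (see \cite{h}).

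Functions of the type (\ref{psi}) were used by Monneau, Roquejoffre and Roussier-Michon \cite{mrr} as subsolutions for traveling graphs of the forced mean curvature motion. They also appear in \cite{gwz}. Our barriers are built on distance functions, as in Evans, Soner and Souganidis \cite{ess}, with corrections in the spirit of Fife and McLeod \cite{fm}. The new point is to use surfaces parallel to the level sets of $\psi_\mu$ at a distance which grows like the power $2/3$ of the time to the nearer end of the time interval. All errors then become integrable in time, whatever the shape of the level sets. The uniqueness proof uses sliding in time, as in \cite{bh}.

\medskip\noindent{\bf Outline of the paper.} Section~\ref{s2} contains the barrier construction. The solutions $u_\mu$ are constructed and compared in Section~\ref{s3}. Section~\ref{s4} shows that there are no other solutions with bounded width, which completes the proof of Theorem~\ref{th1}. Theorem~\ref{th2} and Corollary~\ref{cor} are proved in Section~\ref{s5}.

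\section{Propagation along the level sets of a phase}\label{s2}

From now on, except in Proposition~\ref{proplanar}, we assume (\ref{phi}). After the change of variables $(t,x)\mapsto(c^2t/4,cx/2)$, we may suppose that
$$c=2.$$
We set $n=N-1$, we extend $f$ by $0$ outside $[0,1]$, and $L_f$ denotes its Lipschitz constant. In this section, the constants $C$ depend only on $f$ and $N$. Recall that, by parabolic estimates, the set of entire solutions is compact in $C^{1,2}_{loc}$.

Fix $z_0>0$ with $\phi(z_0)\le\delta_*/2$ and $\phi(-z_0)\ge1-\delta_*/2$. For $z\ge z_0$, one has $\phi'(z)+2\phi(z)=\int_z^\infty f(\phi)\le0$. Hence
\be\label{tail}
\phi(z)+|\phi'(z)|\le Ce^{-2z}\quad\hbox{for }z\ge0.
\ee
Let $I(s)$ be the mean of $e^{s\omega_1}$ over $\omega\in\S^n$. The function $x\mapsto I(\lambda|x|)$ solves $\Delta v=\lambda^2v$, and $I(s)\ge C^{-1}(1+s)^{-n/2}e^s$ for $s\ge0$.

\subsection{Phases and the curvature of their level sets}

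Set
$$K(\xi)=(2\pi)^{-n/2}(1+|\xi|)^{-n/2}e^{-|\xi|},\qquad V_\mu(x)=\int_{\S^n}e^{-x\cdot e}\,d\mu(e).$$
The function $\ln K$ is globally Lipschitz. A {\it phase} is a function
$$\psi=-\ln V,\qquad V=K*k+V_\mu\not\equiv0,$$
where $0\le k\in L^\infty(\R^N)$ and $\mu\in\M\cup\{0\}$. We write $\rho(y)=\dist(y,\supp k)$, with $\rho=+\infty$ if $k=0$. A phase is continuous, and it is smooth where $\rho>0$. Adding a constant to a phase gives a phase. At a point where $p=|\nabla\psi|>0$, set
$$m=\frac1p-1,\qquad H=-\frac1p\,\mathrm{tr}\big(D^2\psi|_{(\nabla\psi)^\perp}\big).$$
The level sets $\{\psi=2t\}$ have normal velocity $2+2m$ and mean curvature $H$. The next lemma compares these two quantities.

\begin{lem}\label{lemcurv}
Let $r$ be large enough and let $\rho(y)\ge r$. Then, at the point $y$,
\be\label{basic}
|\nabla\psi|\le1+C/r,\qquad|\Delta V-V|\le Cr^{-2}V.
\ee\par
{\rm(a)} If $p>0$, then $H\le2m+C(|m|/r+r^{-2})$.\par
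{\rm(b)} If $\psi\ge\psi(y)$ in a ball of radius $D\in[r/2,2r]$ having $y$ on its boundary, then $p>0$ and $H\ge2m-Cr^{-2}$.
\end{lem}

\noindent{\bf Proof.} The measures $K(y-y')k(y')dy'/V(y)$ and $e^{-y\cdot e}d\mu(e)/V(y)$ together form a probability measure, whose expectation is denoted by $\E$. For a point $y'$, set $\varrho=|y-y'|\ge r$ and $e=(y-y')/\varrho$. For a point $e\in\S^n$, set $\varrho=+\infty$. Differentiating $K$ gives, at $y$,
$$\nabla\psi=\E\Big[\Big(1+\frac n{2\varrho}\Big)e\Big]+O(r^{-2}),\qquad\frac{D^2V}V=\E\Big[\Big(1+\frac N\varrho\Big)e\otimes e-\frac{\mathrm{Id}}\varrho\Big]+O(r^{-2}).$$
This yields (\ref{basic}). Write $\nabla\psi(y)=p\nu$ with $|\nu|=1$, and let $a=1-e\cdot\nu\in[0,2]$. Then
\be\label{p}
p=1-\E a+\E\frac n{2\varrho}+O\Big(\frac{\E a}r+\frac1{r^2}\Big),\qquad\E a\le1-p+\frac Cr.
\ee
On $\nu^\perp$, one has $D^2\psi=-D^2V/V$, and the projection $e^\perp$ of $e$ satisfies $|e^\perp|^2=2a-a^2$. Thus, if $p>0$, then $pH=\E[2a-a^2-n/\varrho]+O(\E a/r+r^{-2})$. With (\ref{p}), this becomes
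\be\label{pH}
pH=2(1-p)-\E a^2+O\big(|1-p|/r+r^{-2}\big).
\ee
Dividing by $p$ and using $1/p=1+m$ gives (a).

In case (b), we can take for $\nu$ the inner normal of the ball at $y$. If $|h|^2\le2D$ and $h\cdot\nu\ge1$, then $y+h$ lies in the closed ball. Moreover $|y+h-y'|\le\varrho+h\cdot e+|h|^2/(2\varrho)$, so that $K(y+h-y')\ge C^{-1}e^{-h\cdot e}K(y-y')$. Therefore
$$\E\,e^{-h\cdot e}\le C\,V(y+h)/V(y)\le C.$$
Taking $h=\nu\pm\sqrt D\,\xi$, with $\xi$ in an orthonormal basis of $\nu^\perp$, gives $\E|e^\perp|^4\le CD^{-2}$. Taking $h=\sqrt D\,\nu$ shows that the event $\{e\cdot\nu\le-1/2\}$ has probability at most $Ce^{-\sqrt D/2}$. Outside this event, $a\le2|e^\perp|^2$. Hence $\E a^2\le Cr^{-2}$. Then $p=1+O(1/r)$ by (\ref{p}), and (b) follows from (\ref{pH}).\hfill$\Box$

\subsection{The comparison estimate}

Given a phase $\psi$ and a number $R>1$, we set
$$\alpha=\frac1{6N},\qquad Z(t,x)=e^{-\alpha(\psi(x)-2t)},\qquad\eta_R=1-\phi(-\ln R)+\frac1R.$$
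Note that $\eta_R\to0$ as $R\to+\infty$.

\begin{pro}\label{procomp}
There are $R_*$ and $C_1\ge1$, depending only on $f$ and $N$, with the following property. Let $R\ge R_*$, so that $\delta:=C_1R^{-1/2}\le1$ and $\eta_R\le\delta_*$. Let $0\le u\le1$ be continuous in $[t_1,+\infty)\times\R^N$ and solve $(\ref{eq})$ for $t>t_1$. Let $\psi$ be a phase such that
\be\label{H}
\rho(y)\ge2R+\frac{\psi(y)-2t_1}2\quad\hbox{whenever }\psi(y)\ge2t_1-R.
\ee\par
{\rm(a)} Assume that, for all $x$ and all $y$ with $\psi(y)\ge2t_1+R$,
\begin{align}
u(t_1,x)&\le\phi(R-|x-y|)+e^{-R},\label{U1}\\
u(t_1,y)&\le R^{-3}Z(t_1,y).\label{U2}
\end{align}
Then, for all $t>t_1$, all $x$ and all $y$ with $\psi(y)\ge2t+R+\delta$,
$$u(t,x)\le\phi(R-|x-y|)+R^{-3}Z(t,x)\quad\hbox{and}\quad u(t,y)\le R^{-3}Z(t,y).$$\par
{\rm(b)} Assume that, for all $x$ and all $y$ with $\psi(y)\le2t_1-R$,
\be\label{L1}
u(t_1,x)\ge\phi(|x-y|-R)-e^{-R}.
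\ee
Then, for all $t>t_1$, all $x$ and all $y$ with $\psi(y)\le2t-R-\delta$,
$$u(t,x)\ge\phi(|x-y|-R)-R^{-3}Z(t,x)\quad\hbox{and}\quad u(t,y)\ge1-\eta_R.$$
\end{pro}

\noindent{\bf Proof.} Fix $t_2>t_1$. For $t\in[t_1,t_2]$, set
$$r(t)=\big(R^{3/2}+\min(t-t_1,t_2-t)\big)^{2/3},\qquad b(t)=A\int_{t_1}^tr^{-2},\qquad\ell^\pm(t)=2t\pm(r(t)+b(t)).$$
The constant $A\ge1$ is chosen in Steps 2 and 3. The constants $C$ do not depend on $A$, and $R_*$ is taken large once $A$ is fixed. Time derivatives are left derivatives. We have $r(t_1)=r(t_2)=R$, $|r'|\le\frac23r^{-1/2}$ and $b\le6AR^{-1/2}$, and we take $C_1=6A$. Also $|(\ell^\pm)'-2|\le r^{-1/2}\le1$.

Since $\ell^-(t)\ge2t_1-R$ and $r(t)\le R+\frac23R^{-1/2}(t-t_1)$, assumption (\ref{H}) gives
\be\label{far}
\rho\ge2R+t-t_1-\frac{r(t)+1}2\ge r(t)\quad\hbox{in }\{\psi\ge\ell^-(t)\}.
\ee
Thus Lemma~\ref{lemcurv} applies in this set. Let $Y=r^{-3}Z=r^{-3}(e^{2t}V)^\alpha$. Since $\Delta Z\le\alpha Z\Delta V/V$ and $Z_t=2\alpha Z$,
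\be\label{Y}
Y_t-\Delta Y\ge\frac\alpha2\,Y\quad\hbox{in }\{\psi\ge\ell^-(t)\}.
\ee
Note also that $Y<1$ implies $\psi-2t>-r/4$.

We use the comparison principle in the following form. Let $\overline u\ge0$ be lower semicontinuous in $[t_1,t_2]\times\R^N$, with $\overline u\ge u$ at time $t_1$. Suppose that, at each point $(t,x)$ with $t>t_1$ and $\overline u(t,x)<1$, there is a $C^{1,2}$ function $w\ge\overline u$, defined near $(t,x)$ for times $t'\le t$, such that $w=\overline u$ and $w_t-\Delta w\ge f(w)$ at $(t,x)$. Then $\overline u\ge u$. Indeed, let $P=\vartheta e^{(L_f+N+1)t}(1+|x|^2)^{1/2}$ with $\vartheta>0$. At the first time when $u-\overline u-P$ has a nonnegative maximum, $u-w-P$ would have a local maximum equal to $0$. This would give $0\le f(u)-f(w)-(L_f+1)P<0$. The symmetric statement holds for lower barriers.

\medskip{\it Step 1: the distance functions.} Set
$$d^+(t,x)=\dist\big(x,\{\psi\ge\ell^+(t)\}\big),\qquad d^-(t,x)=\dist\big(x,\{\psi\le\ell^-(t)\}\big).$$
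Both are lower semicontinuous. Let $t>t_1$ and $D=d^\pm(t,x)$. Assume that $r/2\le D<+\infty$ in the $+$ case, and that $r/2\le D\le2r$ in the $-$ case. We claim that there is a $C^{1,2}$ function $\tilde d\ge d^\pm$, defined near $(t,x)$ for $t'\le t$, such that, at $(t,x)$,
\be\label{dist}
\tilde d=d^\pm,\qquad|\nabla\tilde d|=1,\qquad\tilde d_t-\Delta\tilde d\ge\pm2+r'+(A-C)\,r^{-2}.
\ee
Let $y$ be a nearest point, so that $\psi(y)=\ell^\pm(t)$.

Suppose first that $\nabla\psi(y)=0$. By Lemma~\ref{lemcurv}(b), we are in the $+$ case. Let $\omega=(x-y)/D$ and $B>0$. For $t'\le t$ close to $t$, the point $y+B(t-t')\omega$ belongs to $\{\psi\ge\ell^+(t')\}$, because $(\ell^+)'\ge1$. The function $\tilde d(t',x')=|x'-y-B(t-t')\omega|$ satisfies $\tilde d_t-\Delta\tilde d=B-n/D$ at $(t,x)$, and (\ref{dist}) holds for large $B$.

Suppose now that $\nabla\psi(y)=p\nu$ with $p>0$, so that $x=y\mp D\nu$. Near $y$, the level set $\{\psi=\ell^\pm(t')\}$ is a graph $\{y+\xi+h(t',\xi)\nu;\ \xi\in\nu^\perp\}$. At $(t,0)$, one has $h=0$, $\nabla h=0$, $h_t=(\ell^\pm)'(1+m)$ and $\Delta h=H$. For $\lambda>0$, let
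$$\tilde d(t',x')=\big|x'-y-\lambda\xi-h(t',\lambda\xi)\nu\big|,\qquad\xi=(x'-x)^\perp.$$
Then $\tilde d\ge d^\pm$, the first two conditions in (\ref{dist}) hold, and
$$\tilde d_t-\Delta\tilde d=\pm\big((\ell^\pm)'(1+m)-\lambda^2H\big)-\frac{n(1-\lambda)^2}D\quad\hbox{at }(t,x).$$
By Lemma~\ref{lemcurv}, $\pm H\le\pm\theta m+Cr^{-2}$, where $\theta=2+C\,\mathrm{sign}(m)/r$ in the $+$ case and $\theta=2$ in the $-$ case. We choose $\lambda^2=(\ell^\pm)'/\theta$. The terms in $m$ then cancel, and $(1-\lambda)^2\le C/r$. Hence $\tilde d_t-\Delta\tilde d\ge\pm(\ell^\pm)'-Cr^{-2}$, which is (\ref{dist}).

\medskip{\it Step 2: proof of {\rm(a)}.} Let $\chi$ be smooth and nonincreasing, equal to $1$ in $(-\infty,1/4]$ and to $0$ in $[1/3,+\infty)$. Set
$$\Phi(t,z)=\phi(z)\chi(z/r(t)),\qquad z=r-d^+,\qquad\overline u=\Phi(t,z)+Y,$$
with $\Phi(t,-\infty)=1$. We have $\Phi_z\le0$ and, by (\ref{tail}),
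\be\label{res}
0\le\phi-\Phi\le Ce^{-r/2},\qquad|\Phi_t|+|\Phi_{zz}+2\Phi_z+f(\Phi)|\le Ce^{-r/2}.
\ee
Where $d^+>0$, one has $Y\ge r^{-3}e^{-\alpha(r+1)}$, which is much larger than $e^{-r/2}$. Hence $u\le\overline u$ at time $t_1$, by (\ref{U1}) where $d^+>0$ and by (\ref{U2}) where $d^+=0$. If $z\ge-z_0$, integrating (\ref{basic}) from a nearest point to $x$ gives $\psi(x)\ge\ell^+-(1+C/r)(r+z_0)\ge2t-C$. Therefore
\be\label{Yup}
Y\le Cr^{-3}\quad\hbox{where }z\ge-z_0.
\ee

Let $t>t_1$ and $\overline u(t,x)<1$. Then $d^+(t,x)$ is finite and (\ref{Y}) holds at $(t,x)$. If $d^+(t,x)<r/2$, then $\overline u=Y$ nearby for $t'\le t$, since $d^+$ is nondecreasing in time. We can take $w=Y$, because $f(Y)\le0$ by (\ref{Yup}). If $d^+(t,x)\ge r/2$, take $w=\Phi(\cdot,r-\tilde d)+Y$. By (\ref{dist}), (\ref{res}) and (\ref{Y}),
$$w_t-\Delta w-f(w)\ge(A-C)\,r^{-2}|\Phi_z|+f(\Phi)-f(\Phi+Y)\quad\hbox{at }(t,x).$$
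If $z\le-z_0$, then $\Phi\ge1-\delta_*$. If $z\ge z_0$, then $\Phi+Y\le\delta_*$. In both cases $f(\Phi)\ge f(\Phi+Y)$. If $|z|\le z_0$, then $|\Phi_z|\ge\min_{[-z_0,z_0]}|\phi'|>0$, and (\ref{Yup}) shows that the right-hand side is nonnegative for large $A$. Hence $u\le\overline u$. At the arbitrary time $t_2$, this gives (a).

\medskip{\it Step 3: proof of {\rm(b)}.} The set $\{\psi\le\ell^-(t)\}$ is not empty: it contains $\supp k$ by (\ref{far}), and $V$ is unbounded if $k=0$. By (\ref{basic}), $V$ has no local maximum on $\{\psi=\ell^-(t)\}$. It follows that $d^-$ is continuous. Set now $z=d^--r$. The ball $B(x,d^-)$ lies in $\{\psi>\ell^-\}$, so that (\ref{basic}) gives
\be\label{psiup}
\psi(x)-2t\le(1+C/r)\,d^--r.
\ee
Hence $Y\ge1$ if $d^-<r/2$. If $d^->2r$, then $\psi-2t\le2z$, and $Y\ge r^{-3}e^{-2\alpha z}\ge\phi(z)$ by (\ref{tail}). Thus
\be\label{range}
\phi(z)-Y>0\ \Longrightarrow\ r/2\le d^-\le2r.
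\ee
In this range, $V\le e^{-\ell^-}$ and $\Delta V\ge\lambda^2V$ in $B(x,d^-)$, with $\lambda=1-Cr^{-2}$. The maximum principle yields $V(x)\le e^{-\ell^-}/I(\lambda d^-)\le Cr^{n/2}e^{-2t-z}$, whence
\be\label{Ylow}
Y\le Cr^{-2}e^{-\alpha z}\quad\hbox{if }r/2\le d^-\le2r.
\ee
Define
$$\underline u=\phi(z)-Y\ \hbox{ if }z\ge-\ln R,\qquad\underline u=\max\big(\phi(z)-Y,\,1-\eta_R\big)\ \hbox{ if }z<-\ln R.$$
By (\ref{Ylow}), $Y<1/R$ when $-\ln R\le z\le0$, so that $\underline u$ is continuous. At time $t_1$, (\ref{psiup}) and (\ref{range}) give $Y\ge e^{-R}$ wherever $\phi(z)-Y>0$. Hence (\ref{L1}) implies that $\underline u\le u$ at time $t_1$.

Let $t>t_1$ and $\underline u(t,x)>0$. If $z<-\ln R$ and $\underline u(t,x)=1-\eta_R$, we take $w\equiv1-\eta_R$, for which $f(w)\ge0$. Otherwise, (\ref{range}) allows us to take $w=\phi(\tilde d-r)-Y$, and
$$w_t-\Delta w-f(w)\le-(A-C)\,r^{-2}|\phi'(z)|+f(\phi(z))-f(\phi(z)-Y)\quad\hbox{at }(t,x).$$
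If $z\ge z_0$, then $\phi(z)\le\delta_*$. If $z\le-z_0$, then $\phi(z)-Y\ge1-\delta_*$, either because $Y<1/R$ or because $\underline u\ge1-\eta_R$. In both cases $f(\phi(z))\le f(\phi(z)-Y)$. If $|z|\le z_0$, the right-hand side is nonpositive for large $A$, by (\ref{Ylow}). Hence $\underline u\le u$, and (b) follows at time $t_2$.\hfill$\Box$

\section{The solution associated with a measure}\label{s3}

In this section we construct $u_\mu$ and prove that $u_\mu$ and $\mu$ determine each other. For the probability measure $e^{-x\cdot e}d\mu(e)/V_\mu(x)$, the mean of $e$ is $\nabla\psi_\mu(x)$ and its covariance matrix is $-D^2\psi_\mu(x)$, whose trace is $\sigma_\mu(x)$. Hence
\be\label{var}
\|D^2\psi_\mu\|\le\sigma_\mu,\qquad|\nabla\sigma_\mu|\le2\sigma_\mu,\qquad V_\mu(x)\sigma_\mu(x)=\min_{\omega\in\R^N}\int|e-\omega|^2e^{-x\cdot e}d\mu(e).
\ee
If $e_0\in\supp\mu$ and $x=-se_0$, this probability measure concentrates at $e_0$ as $s\to+\infty$, and
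\be\label{flat}
\psi_\mu(-se_0)\to-\infty,\qquad\sigma_\mu(-se_0)\to0.
\ee
If $u$ is associated with $\mu$, then $u(\cdot+t,\cdot+x)$ is associated with the measure $e^{2t-x\cdot e}d\mu(e)$, of mass $e^{2t-\psi_\mu(x)}$, with the same constants $M_\epsilon$. For fixed constants, (\ref{ass}) is preserved under limits of $u$ and $\mu$. We thus have the following {\it compactness property}: if $\psi_\mu(x_j)-2t_j$ is bounded, a subsequence of $u(\cdot+t_j,\cdot+x_j)$ converges to a solution associated with the limit of the corresponding measures.

\subsection{Existence}

\begin{lem}\label{lemass}
Let $u$ be an entire solution and $\psi=\psi_\mu$. Assume that, for all $R\ge R_0$ and all $t,x,y$, with $\delta=C_1R^{-1/2}$,
\be\label{PR}
\left\{\begin{array}{l}
\psi(y)\ge2t+R+2\delta\ \Longrightarrow\ u(t,x)\le\phi(R-|x-y|)+2R^{-3}Z(t,x),\ \ u(t,y)\le R^{-3},\vspace{3pt}\\
\psi(y)\le2t-R-2\delta\ \Longrightarrow\ u(t,x)\ge\phi(|x-y|-R)-2R^{-3}Z(t,x),\ \ u(t,y)\ge1-\eta_R.
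\end{array}\right.
\ee
Then $u$ is associated with $\mu$, with constants depending only on $R_0$, $f$ and $N$.
\end{lem}

\noindent{\bf Proof.} Let $s=\psi(x)-2t$ and $\epsilon>0$. The bounds on $u(t,y)$ provide $M$ such that $|u(t,x)-\phi(s)|\le\epsilon$ if $|s|>M$. Choose $R\ge\max(R_0,M+3)$ with $\delta\le1$ and $2R^{-3}e^{\alpha M}+3\delta\|\phi'\|_\infty\le\epsilon$, and let $|s|\le M$. Let $\sigma_\mu(x)$ be small enough, depending only on $R$, and set $\nu=\nabla\psi(x)/|\nabla\psi(x)|$. By (\ref{var}), $|\psi(x+a\nu)-\psi(x)-a|\le\delta$ for $|a|\le2R$. We apply (\ref{PR}) with $y=x+(R+3\delta-s)\nu$ and with $y=x-(R+3\delta+s)\nu$. This gives
$$\phi(s+3\delta)-2R^{-3}e^{\alpha M}\le u(t,x)\le\phi(s-3\delta)+2R^{-3}e^{\alpha M},$$
whence $|u(t,x)-\phi(s)|\le\epsilon$.\hfill$\Box$\medskip

Given $\mu\in\M$, solve (\ref{eq}) for $t>t_1$ with the initial value $\phi(\psi_\mu-2t_1)$. Condition (\ref{H}) holds since $\rho=+\infty$. For all large $R$, (\ref{U1}) and (\ref{L1}) hold because $\psi_\mu$ is $1$-Lipschitz, and (\ref{U2}) follows from (\ref{tail}). Let $t_1\to-\infty$ along a suitable sequence. By Proposition~\ref{procomp}, the limit is an entire solution satisfying (\ref{PR}), with $R_0$ independent of $\mu$. We call it $u_\mu$. It is associated with $\mu$, with constants independent of $\mu$.

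Since $u_\mu(t,x)$ tends to $0$ and $1$ as $t\to-\infty$ and $+\infty$, the strong maximum principle gives $0<u_\mu<1$. The mean of $V_\mu$ on $\partial B(x,L)$ is $I(L)V_\mu(x)$, so this sphere contains a point $y$ with $\psi_\mu(y)\le\psi_\mu(x)-\ln I(L)$. Together with (\ref{ass}), this shows that $u_\mu$ has bounded width.

\subsection{Comparison and uniqueness}

\begin{lem}\label{lemorder}
If $u$ and $\tilde u$ are associated with $\mu$ and $\tilde\mu$, and if $\mu\le\tilde\mu$, then $u\le\tilde u$.
\end{lem}

\noindent{\bf Proof.} Write $\psi=\psi_\mu\ge\tilde\psi=\psi_{\tilde\mu}$ and $\tilde u^s=\tilde u(\cdot+s,\cdot)$. Call $s\ge0$ {\it bad} if $\sup(u-\tilde u^s)>0$. We first show that there is $M$ such that, for each bad $s$, there is a point $(t,x)$ with
\be\label{bad}
u(t,x)>\tilde u^s(t,x),\qquad2s-M\le\tilde\psi(x)-2t\le\psi(x)-2t\le M.
\ee
Along a maximizing sequence $(t_j,x_j)$ of $u-\tilde u^s$, the values of $\tilde u^s$ stay away from $1$. Hence $\psi(x_j)-2t_j$ is bounded from below. After translation and extraction, we get entire solutions $v$ and $\tilde v$ such that $v-\tilde v$ has a positive maximum at $(0,0)$, and $v(t,0)\to0$ as $t\to-\infty$. Let $t^*$ be the smallest $t$ such that the maximum is attained at $(t,0)$. If $v<\delta_*$ or $\tilde v>1-\delta_*$ at $(t^*,0)$, then $(\partial_t-\Delta)(v-\tilde v)\le0$ nearby, and the strong maximum principle contradicts the choice of $t^*$. Thus there are points where $u>\tilde u^s$, $u>\delta_*/2$ and $\tilde u^s<1-\delta_*/2$. They satisfy (\ref{bad}), by (\ref{ass}).

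In particular, bad numbers are at most $M$. Suppose that there is one. Bad numbers form an open subset of $[0,+\infty)$, so their supremum $s^*$ is positive and $u\le\tilde u^{s^*}$. Take bad numbers $s_j\to s^*$ and translate by the corresponding points (\ref{bad}). By the compactness property, we obtain limits, still denoted by $u,\tilde u$ and $\mu\le\tilde\mu$, such that $u\le\tilde u^{s^*}$ with equality at $(0,0)$. Hence $u=\tilde u^{s^*}$ for $t\le0$.

By (\ref{flat}), there are points $y_j$ with $\sigma_{\tilde\mu}(y_j)\to0$ and $\tau_j:=\tilde\psi(y_j)/2\to-\infty$. Then
$$u(\tau_j,y_j)=\tilde u(\tau_j+s^*,y_j)\to\phi(-2s^*)\in(1/2,1).$$
So $\psi(y_j)-2\tau_j=\psi(y_j)-\tilde\psi(y_j)\ge0$ is bounded. Since $V_\mu\sigma_\mu\le V_{\tilde\mu}\sigma_{\tilde\mu}$ by (\ref{var}), we get $\sigma_\mu(y_j)\to0$. Now (\ref{ass}) gives $\limsup u(\tau_j,y_j)\le\phi(0)=1/2$, a contradiction.\hfill$\Box$\medskip

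Taking $\mu=\tilde\mu$ completes the proof of Theorem~\ref{th1}(i).

\begin{lem}\label{leminj}
If $u_\mu=u_{\tilde\mu}$, then $\mu=\tilde\mu$.
\end{lem}

\noindent{\bf Proof.} For each $x$, there is $t$ with $u_\mu(t,x)=1/2$. Hence $\psi_\mu-\psi_{\tilde\mu}$ is bounded. Let $a$ be its supremum and $(x_j)$ a maximizing sequence. Translating by $(\psi_\mu(x_j)/2,x_j)$ and passing to the limit, we get a solution associated with two measures $\mu_\infty$ and $\tilde\mu_\infty$. The function $e^aV_{\mu_\infty}-V_{\tilde\mu_\infty}$ is a nonnegative solution of $\Delta V=V$ and vanishes at $0$, so it vanishes identically. Thus $\psi_{\mu_\infty}=\psi_{\tilde\mu_\infty}+a$ and $\sigma_{\mu_\infty}=\sigma_{\tilde\mu_\infty}$. Applying (\ref{ass}) at the points (\ref{flat}), with $2t=\psi_{\mu_\infty}(x)$, gives $\phi(0)=\phi(-a)$, that is $a=0$. By symmetry, $V_\mu=V_{\tilde\mu}$. The Laplace transform being injective, $\mu=\tilde\mu$.\hfill$\Box$\medskip

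The map $\mu\mapsto u_\mu$ is continuous, by uniqueness and because the constants $M_\epsilon$ are uniform. Conversely, if $u_{\mu_j}\to u_\mu$, then (\ref{ass}) at $(0,0)$ shows that the masses of $\mu_j$ stay in a compact subset of $(0,+\infty)$. By Lemma~\ref{leminj}, $\mu$ is the only limit point of $(\mu_j)$. Hence the map is a homeomorphism onto its range.

\section{Representation of the solutions with bounded width}\label{s4}

Throughout this section, $0<u<1$ is an entire solution with bounded width, and the constants may depend on $u$. We first locate its level sets up to a bounded error, and then we make the error small where the interface is flat. Set
$$E(t)=\{x;\ u(t,x)>1/2\},\qquad W_t=e^{-2t}\,K*\one_{E(t)}.$$
For $R\ge R_*$, let $R'$ be such that $\phi(R'-R)\le e^{-R}$ and $\phi(R-R')\ge1-e^{-R}$. Then (\ref{U1}) and (\ref{L1}) are automatically true when $|x-y|\ge R'$.

\subsection{Location of the level sets}

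\begin{lem}\label{lemrough}
There is $C$ such that, for all $(t,x)$,
\be\label{decay}
K*\one_{E(t)}(x)\ge C^{-1}e^{-2\,\dist(x,E(t))},\qquad u(t,x)\le Ce^{-\dist(x,E(t))/3}.
\ee
For every $\epsilon>0$, there is $M_\epsilon>0$ such that, for all $t>t_0$ and all $x$,
\be\label{rough}
e^{2t}W_{t_0}(x)\ge e^{M_\epsilon}\ \Longrightarrow\ u(t,x)\ge1-\epsilon,\qquad e^{2t}W_{t_0}(x)\le e^{-M_\epsilon}\ \Longrightarrow\ u(t,x)\le\epsilon.
\ee
\end{lem}

\noindent{\bf Proof.} {\it Step 1: the lower bound.} There is $C_2=C_2(N)>0$ such that every nonempty union $S$ of unit balls satisfies
\be\label{thick}
\tfrac12\dist(\cdot,S)-C_2\le-\ln(K*\one_S)\le2\,\dist(\cdot,S)+C_2.
\ee
Fix $R\ge R_*$. Let $S(t)\subset E(t)$ be the union of the balls $B(y,1)$ such that $u(t,\cdot)\ge1-e^{-R}$ in $B(y,4C_2+6R+R'+2)$. By compactness and the strong maximum principle, $y\in S(t)$ as soon as $u(t,y)$ is close enough to $1$. Since $u$ has bounded width, $S(t)$ is not empty and
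\be\label{toS}
u(t,x)\to0\ \hbox{ as }\dist(x,S(t))\to+\infty,\ \hbox{ uniformly in }t.
\ee
In particular, $E(t)$ stays within a bounded distance of $S(t)$. Since $\ln K$ is Lipschitz, this gives
\be\label{ES}
K*\one_{S(t)}\le K*\one_{E(t)}\le C_R\,K*\one_{S(t)}.
\ee
The first inequality in (\ref{decay}) follows from (\ref{thick}).

Consider the phase $\psi=2t_0-\ln(K*\one_{S(t_0)})-C_2-4R$. By (\ref{thick}), $\psi-2t_0\le2\rho-4R$, so that (\ref{H}) holds with $t_1=t_0$. If $\psi(y)\le2t_0-R$, then $\rho(y)\le4C_2+6R$, and $u(t_0,\cdot)\ge1-e^{-R}$ in $B(y,R')$. Thus (\ref{L1}) holds. By Proposition~\ref{procomp}(b), $u(t,y)\ge1-\eta_R$ whenever $t>t_0$ and $\psi(y)\le2t-R-1$. As $R$ is arbitrary, (\ref{ES}) gives the first implication in (\ref{rough}). We also obtain
\be\label{spread}
\{\dist(\cdot,S(t_0))\le t-t_0\}\subset E(t)\quad\hbox{for }t>t_0.
\ee

{\it Step 2: exponential decay.} Take $R=R_*$, and let $L$ be such that $u(s,\cdot)\le\delta_*$ at distance at least $L$ from $S(s)$, for all $s$. Assume that $D=\dist(x,E(t))>L$. By (\ref{spread}), $\dist(x,S(s))\ge D+t-s$ for $s\le t$. In the cone
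$$\big\{(s,x');\ s\le t,\ |x'-x|\le D-L+\tfrac34(t-s)\big\},$$
we thus have $u\le\delta_*$, so that $u$ is a subsolution of the heat equation. By (\ref{toS}), $u\to0$ uniformly in this cone as $s\to-\infty$. The caloric function $Ce^{-(D-L)/3}e^{(s-t)/4}I(|x'-x|/2)$ is at least $1$ on the lateral boundary, because $I(a/2)\ge C^{-1}e^{a/3}$. The maximum principle gives the second inequality in (\ref{decay}).

{\it Step 3: the upper bound.} Take $R=R_*$ and $\psi=-\ln W_{t_0}-a$. By (\ref{decay}), $\psi-2t_0\le2\rho+C-a$, and
$$u(t_0,x)\le Ce^{-\rho(x)/3}\le Ce^{-(\psi(x)-2t_0+a)/6}.$$
If $a$ is large, independently of $t_0$, then (\ref{H}), (\ref{U1}) and (\ref{U2}) hold with $t_1=t_0$. Proposition~\ref{procomp}(a) gives $u(t,y)\le R^{-3}Z(t,y)$ when $\psi(y)\ge2t+R+1$. This proves the second implication in (\ref{rough}).\hfill$\Box$\medskip

Let $\mu_{t_0}$ be the image of the measure $e^{-2t_0}K(y)\one_{E(t_0)}(y)\,dy$ under the map $y\mapsto-y/|y|$. Its mass is $W_{t_0}(0)$. By (\ref{rough}) at the point $(0,0)$, this mass stays in a compact subset of $(0,+\infty)$ for $t_0<0$. By (\ref{decay}), it follows that $\dist(0,E(t_0))\to+\infty$ as $t_0\to-\infty$.

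Fix any sequence $t_0\to-\infty$ along which $\mu_{t_0}$ converges to some $\mu\in\M$, and write $V=V_\mu$, $\psi=\psi_\mu$, $\sigma=\sigma_\mu$. As $|y|\to+\infty$, the difference $K(x-y)/K(y)-e^{x\cdot y/|y|}$ tends to $0$ locally uniformly in $x$. Hence $W_{t_0}\to V$ locally uniformly along the sequence, and (\ref{rough}) gives, in $\R\times\R^N$,
\be\label{rough2}
u\ge1-\epsilon\ \hbox{ where }\psi-2t<-M_\epsilon,\qquad u\le\epsilon\ \hbox{ where }\psi-2t>M_\epsilon.
\ee
Let $M=M_{1/4}$. Then $E(t)\subset\{\psi\le2t+M\}$. If $\psi(x)>2t_0+M$, there is $t>t_0$ with $u(t,x)=1/2$, and both $\psi(x)$ and $-\ln W_{t_0}(x)$ are within $M$ of $2t$. Using also (\ref{decay}) and $|\nabla\psi|\le1$, we get, for every $t_0\in\R$,
\be\label{WV}
e^{-2M}V\le W_{t_0}\le e^{2M}V\ \hbox{ in }\{\psi>2t_0+M\},\qquad u\le Ce^{-(\psi-2t)/3}\ \hbox{ in }\R\times\R^N.
\ee

\subsection{Identification of the measure}

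It remains to prove that $u$ is associated with $\mu$. To do so, we modify $W_{t_0}$ on the part of $E(t_0)$ where $\psi$ is not flat. For positive parameters $\zeta$, $\Theta$ and $\kappa$, set
$$B_{t_0}=e^{-2t_0}K*\one_{E(t_0)\cap\{\sigma>\zeta\}},\quad V^+=W_{t_0}+\Theta B_{t_0}+\kappa V,\quad V^-=W_{t_0}-B_{t_0}+\kappa V.$$
The functions $\psi^\pm=-\ln V^\pm$ are phases.

\begin{lem}\label{leminit}
For every large $R$, there are $\kappa\in(0,e^{-R}]$ and $\Theta,h,\zeta>0$ such that, for every $t_0\in\R$ and with $t_1=t_0+h$, the phase $\psi^+$ satisfies $(\ref{H})$, $(\ref{U1})$ and $(\ref{U2})$, and the phase $\psi^-$ satisfies $(\ref{H})$ and $(\ref{L1})$.
\end{lem}

\noindent{\bf Proof.} Set $\epsilon=e^{-R}$, $\epsilon'=\epsilon/(2+4\|\phi'\|_\infty)$, and
$$M'=M_\epsilon+R',\quad\kappa=\epsilon'e^{-M'},\quad\Theta=e^{2M+M'},\quad M''=M'+2M+1+\ln(1/\kappa).$$
Let $J(s)=\int_{\{\xi_1>s\}}K(\xi)\,d\xi$. By Laplace's method, $e^sJ(s)\to1$ as $s\to+\infty$. Choose $s_0\ge0$ with $|s+\ln J(s)|\le\epsilon'$ for $s\ge s_0$, and let $2h=3R+M+M''+s_0$.

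We have $\psi^\pm\le\psi+\ln(1/\kappa)$. For both phases, $\rho\ge\psi-2t_0-M\ge\psi^\pm-2t_1+3R$, which gives (\ref{H}). If $\psi^+(y)\ge2t_1+R$, then $\psi(y)>2t_0+M$, so that $\psi^+(y)\le\psi(y)+2M$ by (\ref{WV}). Therefore $u(t_1,y)\le Ce^{-(\psi^+(y)-2t_1)/3}$, with $C$ independent of $R$. This gives (\ref{U2}) for large $R$.

Suppose now that no $\zeta$ is suitable. Then there are $\zeta_j\to0$, times $t_{1,j}=t_{0,j}+h$ and points $x_j,y_j$ at which either (\ref{U1}) fails for all $j$, or (\ref{L1}) fails for all $j$. We omit the index $j$ from the times and from the functions. In both cases $|x_j-y_j|\le R'$. Put $s_j=\psi(y_j)-2t_1$.

If (\ref{U1}) fails, then $u(t_1,x_j)>\epsilon$ and $e^{2t_1}V^+(y_j)\le e^{-R}$. Hence $\ln\kappa\le s_j\le M'$. If (\ref{L1}) fails, then $u(t_1,x_j)<1-\epsilon$ and $e^{2t_1}V^-(y_j)\ge e^R$. Hence $s_j\ge-M'$, and (\ref{WV}) gives $s_j\le2M+1$. In this second case, we also have
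\be\label{kap}
\kappa\,e^{2t_1}V(y_j)\le\epsilon'.
\ee
In both cases $|s_j|\le M''$, and (\ref{WV}) applies at $y_j$. Up to a subsequence, one of the following alternatives occurs.

{\it Case 1:} $\inf_j\sigma(y_j)>0$. By (\ref{var}), $\sigma>\zeta_j$ in balls centered at $y_j$ whose radii tend to $+\infty$. Since $h$ is fixed, $e^{2t_1}(W_{t_0}-B_{t_0})(y_j)\to0$. If (\ref{U1}) fails, then
$$e^{-R}\ge\Theta\,e^{2t_1}W_{t_0}(y_j)-o(1)\ge\Theta\,e^{-2M-M'}-o(1)=1-o(1).$$
If (\ref{L1}) fails, then $e^R\le\epsilon'+o(1)$ by (\ref{kap}). Both inequalities are impossible.

{\it Case 2:} $\sigma(y_j)\to0$. Up to a subsequence, $\psi(\cdot+y_j)-2t_1$ converges locally uniformly to $x\cdot e+\beta'$, with $|e|=1$ and $|\beta'|\le M''$, and $x_j-y_j\to\xi$. By (\ref{rough2}) and Theorem~A, we may also assume that
$$u(t+t_1,x+y_j)\to\phi(x\cdot e-2t+\beta)\ \hbox{ locally uniformly,}$$
where $|\beta-\beta'|\le M$. The indicator function of $E(t_0)-y_j$ converges almost everywhere to that of $\{x\cdot e<-2h-\beta\}$. Since $2h+\beta\ge s_0$, dominated convergence gives
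$$e^{2t_1}W_{t_0}(y_j)\to e^{2h}J(2h+\beta)\in\big[e^{-\beta-\epsilon'},e^{-\beta+\epsilon'}\big].$$
If (\ref{U1}) fails, this limit is at most $e^{-R}$, so that $\beta\ge R-\epsilon'$. Then
$$\lim u(t_1,x_j)=\phi(\xi\cdot e+\beta)\le\phi(R-|\xi|-\epsilon')<\phi(R-|\xi|)+\epsilon,$$
a contradiction. If (\ref{L1}) fails, the limit is at least $e^R-\epsilon'\ge e^{R-\epsilon'}$ by (\ref{kap}), so that $\beta\le-R+2\epsilon'$. Then
$$\lim u(t_1,x_j)\ge\phi(|\xi|-R+2\epsilon')>\phi(|\xi|-R)-\epsilon,$$
again a contradiction.\hfill$\Box$\medskip

\noindent{\bf End of the proof of Theorem~\ref{th1}.} We first show that the correction $B_{t_0}$ is negligible. For $y=-s\omega$ with $s\ge1$ and $\omega\in\S^n$, (\ref{var}) and the Cauchy-Schwarz inequality give
$$K(y)V(y)\sigma(y)^2\le s^{-n/2}\int|e-\omega|^4\,e^{-s|e-\omega|^2/2}\,d\mu(e).$$
The integral of the right-hand side over $\omega\in\S^n$ is $O(s^{-n-2})$. Hence $KV\sigma^2\in L^1(\R^N)$. Since $V\ge e^{-2t_0-M}$ in $E(t_0)$ and $\dist(0,E(t_0))\to+\infty$,
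$$B_{t_0}(0)\le e^M\zeta^{-2}\int_{E(t_0)}KV\sigma^2\to0\ \hbox{ as }t_0\to-\infty.$$
As $\ln K$ is Lipschitz, $B_{t_0}\to0$ locally uniformly.

Fix a large $R$ and the parameters of Lemma~\ref{leminit}. Along our sequence $t_0\to-\infty$, the phases $\psi^\pm$ converge locally uniformly to $\psi-\ln(1+\kappa)$. We apply Proposition~\ref{procomp}(a) to $\psi^+$ and Proposition~\ref{procomp}(b) to $\psi^-$, and we pass to the limit at fixed $t,x,y$. Since $\kappa<\delta\le1$, we obtain (\ref{PR}). By Lemma~\ref{lemass}, $u$ is associated with $\mu$, that is $u=u_\mu$.

By Lemma~\ref{leminj}, $\mu$ does not depend on the sequence. Hence $\mu_{t_0}\to\mu$ as $t_0\to-\infty$. In the original variables, this is (\ref{inv}), and part (ii) is proved. Formula (\ref{inv}) shows that $u_\mu\le u_{\tilde\mu}$ implies $\mu\le\tilde\mu$. The other assertions of part (iii) were proved in Section~\ref{s3}.\hfill$\Box$

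\section{Transition fronts and traveling fronts}\label{s5}

We now derive Theorem~\ref{th2} and Corollary~\ref{cor}. The first task is to dispense with the assumption that a planar front exists.

\subsection{Existence of a planar front}

The next proof uses a gradient bound of Modica type. It is obtained from a two-point maximum principle, a technique used for elliptic equations in \cite{ax}.

\begin{pro}\label{proplanar}
Assume $(\ref{f})$. If there is an entire solution $u$ with $\inf u(0,\cdot)=0$ and $\sup u(0,\cdot)=1$, then $(\ref{phi})$ has a solution.
\end{pro}

\noindent{\bf Proof.} Call a pair $(P,c)$ {\it admissible} if $P\in C^1([0,1])$ is positive and $P'=c-f/P$. Such pairs exist: take $c=0$ and $P(1/2)$ large. Admissibility is an open condition on $(P(1/2),c)$.

{\it Step 1.} Let $(P,c)$ be admissible. For small $\eta>0$, the solution of $Q'(s)=c-\eta s-f(s)/Q(s)$ with $Q(1/2)=P(1/2)$ is positive in $[0,1]$. The bounded function $z=\int_u^1ds/Q(s)$ solves
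$$z_t-\Delta z=-c+\eta u+Q'(u)\big(1-|\nabla z|^2\big).$$
Suppose that the supremum of $z(t,x)-z(t,y)-|x-y|$ is positive. After replacing $u$ with a limit of translates, it is attained at some $(t,x,y)$ with $x\ne y$. There, $|\nabla z|=1$ at both points, $z_t(t,x)=z_t(t,y)$ and $\Delta z(t,x)\le\Delta z(t,y)$. Hence $u(t,x)\ge u(t,y)$, which contradicts $z(t,x)>z(t,y)$. So $z$ is $1$-Lipschitz in $x$. Letting $\eta\to0$ and using the assumption on $u(0,\cdot)$, we find, for each $\epsilon\in(0,1/2)$, a number $L_\epsilon$ such that
\be\label{len}
\int_\epsilon^{1-\epsilon}\frac{ds}{P(s)}\le L_\epsilon\quad\hbox{for all admissible pairs }(P,c).
\ee

{\it Step 2.} Let $(P_j,c_j)$ be admissible pairs such that $P_j(1/2)$ tends to its infimum $p^*$. Suppose that $c_j\to+\infty$. Then $P_j'\ge c_j/2$ wherever $P_j\ge2\|f\|_\infty/c_j$. Since $P_j(1/2)$ is bounded, this forces $P_j\le2\|f\|_\infty/c_j$ in $[0,1/4]$ for large $j$, which contradicts (\ref{len}). The case $c_j\to-\infty$ is symmetric. We may thus assume that $c_j\to c$, and the functions $P_j$ are then uniformly bounded.

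Let $U_j$ solve $U_j''+c_jU_j'+f(U_j)=0$, with $U_j(0)=1/2$ and $U_j'(0)=-P_j(1/2)$. Then $U_j'=-P_j(U_j)$ as long as $U_j\in[0,1]$, and $U_j$ converges to a solution $U$ with speed $c$. On the maximal interval around $0$ where $0<U<1$, the function $U$ is nonincreasing, and it takes all values in $(0,1)$ by (\ref{len}). On this interval $U'<0$: at a zero of $U'$ one would also have $U''=0$, and $U$ would be constant. Hence $P=-U'\circ U^{-1}$ is a positive solution of $P'=c-f/P$ in $(0,1)$, with $P(1/2)=p^*$. It extends continuously to $[0,1]$. If $P(0)=P(1)=0$, the interval is $\R$ and $(c,U)$ solves (\ref{phi}).

Otherwise, we claim that some admissible pair satisfies $\tilde P(1/2)=p^*$. By openness, this contradicts the definition of $p^*$. If $P(0)>0$ and $P(1)>0$, take $\tilde P=P$. If $P(0)=0<P(1)$, take $\tilde c<c$ close to $c$, and solve $\tilde P'=\tilde c-f/\tilde P$ with $\tilde P(1/2)=p^*$. Then $\tilde P>0$ in $[1/2,1]$, and
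$$(\tilde P-P)'=\tilde c-c+\frac f{P\tilde P}\,(\tilde P-P).$$
So $\tilde P-P$ is positive in $(0,1/2)$. It is decreasing in $(0,\delta_*)$, where $f\le0$. Thus $\tilde P(0)>0$, and $(\tilde P,\tilde c)$ is admissible. If $P(1)=0<P(0)$, one argues in the same way with $\tilde c>c$.\hfill$\Box$

\subsection{Proofs of Theorem~\ref{th2} and Corollary~\ref{cor}}

\noindent{\bf Proof of Theorem~\ref{th2}.} Let $u$ be a transition front. By Proposition~\ref{proplanar}, (\ref{phi}) has a solution, and we again take $c=2$. Since $u$ has bounded width, $u=u_\mu$ for some $\mu\in\M$. By continuity of the map $\mu\mapsto u_\mu$ and by Theorem~\ref{th1}(iii), there is $\epsilon>0$ such that $u\le1-\epsilon$ on $\{\psi_\mu=2t\}$ and $u>\epsilon$ in $\{\psi_\mu\le2t+1\}$. Since $1-u$ has bounded width too, there is $L>0$ such that, for every $x$, some $y$ satisfies $|y-x|\le L$ and $\psi_\mu(y)\ge\psi_\mu(x)+1$.

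By iteration, there are points $x_j$ with $|x_j|\le jL$ and $V_\mu(x_j)\le e^{-j}V_\mu(0)$. Then $|x_j|\to+\infty$ and, along a subsequence, $x_j/|x_j|\to\omega$. Suppose that $e\cdot\omega<a$ for some $e\in\supp\mu$ and some $a\in(0,1/L)$. Then $V_\mu(x_j)\ge C^{-1}e^{-a|x_j|}\ge C^{-1}e^{-aLj}$ for large $j$ in the subsequence, which is impossible. Hence $e\cdot\omega\ge1/L$ on $\supp\mu$.

Conversely, assume that $\supp\mu$ lies in an open hemisphere. By compactness, $e\cdot\omega\ge a>0$ on $\supp\mu$ for some $\omega\in\S^n$, and so $\omega\cdot\nabla\psi_\mu\ge a$. Therefore $\Gamma_t=\{\psi_\mu=2t\}$ is a Lipschitz graph over $\omega^\perp$, and
$$a\,\dist(x,\Gamma_t)\le|\psi_\mu(x)-2t|\le\dist(x,\Gamma_t).$$
Property (\ref{sep}) follows by taking $y=x\mp r\omega$. By (\ref{ass}), $u_\mu$ is a transition front for the sets $\Omega^\pm_t$ of the statement. The sets $\Omega^-_t$ are convex since $\psi_\mu$ is concave.\hfill$\Box$\medskip

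\noindent{\bf Proof of Corollary~\ref{cor}.} (i) By Theorem~\ref{th1}(iii), $u(\cdot+s,\cdot)\ge u$ for $s>0$. If equality held at one point, it would hold at all earlier times by the strong maximum principle. This is impossible, since $u>0$ and $u(t,x)\to0$ as $t\to-\infty$. The assertion on the level sets then follows from (\ref{ass}).

(ii) The solution $u$ is invariant under the translations $(s,sv)$ if and only if $e^{cs(c-v\cdot e)/2}d\mu(e)=d\mu(e)$ for all $s$. This means that $v\cdot e=c$ on $\supp\mu$.

(iii) By (\ref{ass}), $\psi_\mu$ is bounded from below on a half-space $\{x\cdot e_0\ge a\}$, hence on $\{x\cdot e_0\ge0\}$. If $e\in\supp\mu$ and $e\ne e_0$, there is $\xi$ with $\xi\cdot e_0\ge0>\xi\cdot e$, and $\psi_\mu(s\xi)\to-\infty$ as $s\to+\infty$. So $\supp\mu=\{e_0\}$, and $\psi_\mu(x)=x\cdot e_0+\beta$ for some $\beta\in\R$. Then $\sigma_\mu\equiv0$, and (\ref{ass}) gives $u(t,x)=\phi(x\cdot e_0-ct+\beta)$.\hfill$\Box$

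\end{document}
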